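\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\Sone}{\mathbb S^1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\ve}{\varepsilon}
\newcommand{\Dini}{2+\mathrm{Dini}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dep}{dep}
\newcommand{\dimH}{\dim_{\mathrm H}}

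\begin{document}

\title{Exceptional minimal sets of smooth group actions on the circle:\\ Markov structure and Dippolito's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which actions on a Cantor set arise as minimal sets of finitely generated groups of smooth circle diffeomorphisms. For such a group of class $C^{2+\alpha}$, or more generally $C^{\Dini}$, with a Cantor minimal set $\Lambda$, we prove:
\begin{enumerate}[\indent(1)]
\item The action on $\Lambda$ is conjugate to the action of a subgroup of Thompson's group $T$;
\item $\Lambda$ carries a measure whose Radon--Nikodym derivatives are step functions;
\item All points of $\Lambda$ are radial, except for finitely many orbits of parabolic fixed points;
\item One-sided groups of germs on $\Lambda$ are cyclic.
\end{enumerate}
The converse of (1) is a theorem of Ghys and Sergiescu. Items (2)--(4) also hold for codimension-one foliations, which settles Dippolito's conjecture of 1978 in this regularity. Among group actions, it was known for real-analytic ones. As an application, a $C^\infty$ exceptional minimal set has Hausdorff dimension $1$ exactly when it contains a flat fixed point.

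The proof orders the gaps of $\Lambda$ by word length and derives a finite Markov structure from this order. It assumes no expansion, discreteness or algebraic property of the group.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview and the main theorem}

A group of circle homeomorphisms either has a finite orbit, or acts minimally, or has a unique minimal set which is a Cantor set \cite[Theorem 2.1.1]{Na11}. In the last case the minimal set is called \emph{exceptional}. Since the work of Denjoy and Sacksteder \cite{Sa65} it has been known that smoothness places strong restrictions on such sets. A basic problem, for circle actions and for codimension-one foliations, is to find out what they can be.

The model case is the limit set of a Fuchsian group. Here finite generation alone forces the dynamics to have a finite description.

\begin{theorem}[see \cite{BM74,Ser81}]\label{thm: Fuchsian}
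Let $\Gamma$ be a finitely generated nonelementary Fuchsian group whose limit set is a Cantor set.
\begin{enumerate}[\indent(1)]
\item Every limit point is radial, except for finitely many orbits of parabolic fixed points.
\item The action on the limit set is coded by a Markov map with finitely many branches.
\end{enumerate}
\end{theorem}

A general group of diffeomorphisms does not act on the hyperbolic plane, and the proofs of Theorem~\ref{thm: Fuchsian} do not apply to it. A finite description has nevertheless long been expected. Dippolito \cite{Dip78} conjectured that an exceptional minimal set carries a transverse measure in which the holonomy becomes piecewise linear. For groups, the conjecture appears as Question~16 in Navas's list \cite{NavICM}: is the action of a finitely generated $C^2$ group on its exceptional minimal set topologically conjugate to a piecewise affine action?

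Earlier results either assume some structure or require analyticity. Cantwell and Conlon \cite{CC88} studied the minimal sets that are given in Markov form. Deroin, Kleptsyn and Navas \cite{DKN09} introduced the properties $(\star)$ and $(\Lambda\star)$, which ask that non-expandable points be isolated fixed points, and Filimonov and Kleptsyn \cite{FK12} built Markov partitions under the first of these. For real-analytic groups, Ghys \cite{Gh87} showed that an exceptional minimal set forces the group to be virtually free. Starting from this, property $(\Lambda\star)$ was proved in \cite{DKN18}, Dippolito's conjecture in \cite{pingpong1,pingpong2}, and He, Jiao and Xu \cite{HJX} developed the dimension theory of the minimal set.

That route is closed in class $C^\infty$. Recall that \emph{Thompson's group $T$} consists of the orientation-preserving piecewise affine homeomorphisms of $\RR/\ZZ$ that preserve the dyadic rationals, have finitely many break points, all dyadic, and have slopes in $2^{\ZZ}$. Ghys and Sergiescu \cite{GS87} constructed $C^\infty$ actions of this infinite simple group with an exceptional minimal set. They also proved that the standard action of $T$ is topologically conjugate to a $C^\infty$ action. Our main theorem shows that $T$ accounts for every smooth example.

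We say that a map is $C^{\Dini}$ if it is $C^2$ and its second derivative has a modulus of continuity $\omega$ with $\int_0^1\omega(r)\,dr/r<\infty$. This includes $C^{2+\alpha}$ for every $\alpha>0$. A point is \emph{radial} if arbitrarily small balls around it can be expanded to a definite size, with bounded distortion, by elements of the group.

\begin{maintheorem}
Let $G$ be a finitely generated subgroup of $\Diff_+^{\Dini}(\Sone)$ with an exceptional minimal set $\Lambda$.
\begin{enumerate}[\indent(1)]
\item\label{main: 1} There are a homomorphism $\rho:G\to T$ and a homeomorphism $h$ of the circle such that
\[h\circ g=\rho(g)\circ h\quad\text{on }\Lambda,\qquad\text{for every }g\in G.\]
\item\label{main: 2} There are an atomless probability measure $\mu$ with support $\Lambda$ and an algebraic integer $\theta>1$ such that the Radon--Nikodym derivative of every $g\in G$ is a step function with finitely many jumps and values in $\theta^{\ZZ}$. In particular, $G$ is semiconjugate to a minimal group of piecewise affine homeomorphisms.
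\item\label{main: 3} Every point of $\Lambda$ outside finitely many orbits is radial. If $x$ lies in one of these orbits, then on each side from which $\Lambda$ accumulates at $x$, it is a topologically attracting fixed point of some $f\in G$ with $f'(x)=1$.
\item\label{main: 4} For every $x\in\Lambda$ and each side from which $\Lambda$ accumulates at $x$, the one-sided germs of the maps $g|_\Lambda$ with $g(x)=x$ form a trivial or infinite cyclic group. This group is infinite if $x$ is an endpoint of a gap.
\end{enumerate}
\end{maintheorem}

Together with the smoothing theorem of \cite{GS87}, part \eqref{main: 1} gives a characterization.

\begin{corollary}\label{cor: classification}
Up to topological conjugacy, the following two classes of groups of homeomorphisms of a Cantor set coincide: the restrictions to exceptional minimal sets of finitely generated subgroups of $\Diff_+^\infty(\Sone)$, and those of finitely generated subgroups of $T$. In particular, there are only countably many conjugacy classes, and replacing $C^\infty$ by $C^{\Dini}$ adds none.
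\end{corollary}

\subsection{Behind the main theorem}

\paragraph{Finite generation.}
A radial point is not a density point of $\Lambda$, so part \eqref{main: 3} forces $\Lambda$ to have zero length. It therefore fails for those infinitely generated Fuchsian groups whose limit set is a Cantor set of positive length (see \cite[Section 1.2]{HJX}). The vanishing of the length and the finiteness of the number of orbits of gaps, which are the subject of Questions 14 and 15 in \cite{NavICM}, both occur below as intermediate steps.

\paragraph{Regularity.}
The theorem is false in class $C^{1+\alpha}$ for $\alpha<1$. Denjoy's counterexamples have irrational rotation numbers, while elements of $T$ have rational ones \cite{GS87}. We do not settle the case of class exactly $C^2$, in which the question of \cite{NavICM} is stated. The Dini condition is used once, in Proposition~\ref{prop: key}.

\paragraph{Break points.}
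The derivatives in part \eqref{main: 2} cannot always be locally constant on $\Lambda$, even for Fuchsian groups. Let $f$ be parabolic, repelling on the right of its fixed point and attracting on the left. If its Radon--Nikodym derivative were a constant near that point, finiteness of the mass would make this constant greater than $1$ on the right and less than $1$ on the left. We will see that jumps inside $\Lambda$ occur only at parabolic points.

\paragraph{The action on the gaps.}
All statements concern $\Lambda$. The kernel of $\rho$ consists of the elements that fix $\Lambda$ pointwise, and it can be large. Similarly, part \eqref{main: 3} gives property $(\Lambda\star)$ on the sides from which $\Lambda$ accumulates, and makes no claim about a side that faces a gap.

\subsection{Applications: foliations and dimension}

The proof uses only the pseudogroup generated near $\Lambda$, so it applies to foliations. According to \cite{NavICM}, the conjecture was open there even in the transversely analytic case.

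\begin{theorem}\label{thm: foliation}
Let $X$ be an exceptional minimal set of a transversely oriented, transversely $C^{\Dini}$, codimension-one foliation of a closed manifold. There are a finite union of transverse arcs meeting every leaf of $X$, an atomless probability measure whose support is the trace $\Lambda$ of $X$ on these arcs, and an algebraic integer $\theta>1$ with the following property. The Radon--Nikodym derivative of every holonomy map takes values in $\theta^\ZZ$ and is locally constant on $\Lambda$ outside a discrete set. These discrete sets all lie in a fixed finite union of leaves. Moreover, parts \eqref{main: 3} and \eqref{main: 4} of the Main Theorem hold for the holonomy pseudogroup.
\end{theorem}

He, Jiao and Xu \cite{HJX} proved that $\dimH\Lambda<1$ for real-analytic groups. They also gave a $C^\infty$ example with $\dimH\Lambda=1$, built from a fixed point of infinite multiplicity. We show that this is the only mechanism. Call $x\in\Lambda$ a \emph{flat fixed point} if some element of the group or pseudogroup fixes $x$, is infinitely tangent to the identity at $x$, and is not the identity on any neighborhood of $x$ in $\Lambda$.

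\begin{corollary}\label{cor: dimension}
In the setting of the Main Theorem or of Theorem~\ref{thm: foliation}, assume that the regularity is $C^\infty$. Then $\dimH\Lambda=1$ if and only if $\Lambda$ contains a flat fixed point. In particular, $\dimH\Lambda<1$ for transversely analytic foliations.
\end{corollary}

\subsection{Key ingredients}

\paragraph{Levels of gaps.}
The \emph{level} of a gap is the least number of generators needed to move it into a fixed finite set of gaps. The main estimate says that every gap $J$ of finite positive level lies within distance $O(|J|)$ of a gap of lower level. We prove it by following a cross-ratio along a shortest word. Minimality of the word makes the relevant intervals disjoint at each dyadic scale, and the Dini condition sums the errors over the scales. Cross-ratio distortion is a standard tool in one-dimensional dynamics \cite[Chapter IV]{dMvS}. Control of the projective distortion along words was used for circle actions in \cite{FK14}.

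\paragraph{Bridges and windows.}
The estimate joins each gap to a lower one by an interval that is not much longer than either gap. We call such intervals bridges. Their proportions persist as long as they stay small. The reason is that a loop of small gaps acts almost as the identity, an observation that also underlies Duminy's theorem on ends of leaves (see \cite[Chapter 3]{Na11}). A point that lies in no small bridge is the limit of a canonical chain of bridges, which fills an interval that we call a window. We show that such chains are periodic. This produces the parabolic elements.

\paragraph{A counting function.}
Bridges and windows form a family of intervals which each generator preserves up to finitely many members. Hence the number $N(y)$ of members containing $y$ changes by a step function under each generator. The superlevel sets of $N$ give a Markov structure (Theorem~\ref{thm: Markov}). Giving each gap the length $2^{-tN}$ produces the model in $T$. A Perron--Frobenius eigenvector produces the measure $\mu$, as in Parry's construction of maps of constant slope \cite{Par66}.

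\subsection*{Organization.}
Section~\ref{sec: prelim} fixes the setting and proves two distortion lemmas. Section~\ref{sec: levels} contains the main estimate and the construction of bridges. Section~\ref{sec: parabolic} treats the points that are not covered by small bridges. Section~\ref{sec: Markov} builds the Markov structure, and Section~\ref{sec: proofs} deduces the results stated above.

\subsection*{Notation and conventions.}
The length of an interval $I$ is $|I|$. For $K>0$, we write $I^K$ for the closed $K|I|$-neighborhood of $I$. The \emph{distortion} of $g$ on $I$ is $\sup_{x,y\in I}\log(g'(x)/g'(y))$. A \emph{step function} has finitely many discontinuities, called jumps, and is constant between them. We let $\NN=\{0,1,2,\dots\}$.

\section{Preliminaries}\label{sec: prelim}

\subsection{Cantor systems}

\begin{definition}
A \emph{Cantor system} consists of a Cantor set $\Lambda\subset\RR$ and a finite set $\cS$ of increasing $C^{\Dini}$ diffeomorphisms $s:D_s\to s(D_s)$ between compact intervals, such that:
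\begin{enumerate}[\indent(a)]
\item $\cS$ is closed under inversion;
\item $D_s$ meets $\Lambda$, its endpoints are not in $\Lambda$, and $s(\Lambda\cap D_s)=\Lambda\cap s(D_s)$;
\item the orbit of every point of $\Lambda$ is dense in $\Lambda$.
\end{enumerate}
A \emph{word} is a composition $g=s_m\circ\dots\circ s_1$ of elements of $\cS$. Its natural domain $D_g$ is an interval.
\end{definition}

A group as in the Main Theorem gives a Cantor system. Cut the circle at a point $p\notin\Lambda$, cut each generator $g$ at $p$ and $g^{-1}(p)$, and shrink the resulting intervals slightly. Every word is then a restriction of an element of $G$. Conversely, every element of $G$ is given near $\Lambda$ by finitely many words.

A foliation as in Theorem~\ref{thm: foliation} also gives one. Cover $X$ by finitely many charts of a regular foliated atlas, whose transversals have endpoints outside $X$, and place these transversals disjointly in $\RR$. The transition maps extend beyond the closures of their domains. Since $\Lambda$ is nowhere dense, we can extend them slightly so that (b) holds.

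From now on we fix a Cantor system. Choose $\delta>0$ such that each $D_s$ contains the closed $\delta$-neighborhood of $D_s\cap\Lambda$. Choose $M\geqslant2$ that bounds $s'$ and $|s''/s'|$ for all $s\in\cS$.

A \emph{gap} is a component of $\RR\setminus\Lambda$. The two unbounded gaps have infinite length. We will often use the following consequence of nowhere density:
\begin{equation}\label{eq: gap inside}
\parbox{0.85\textwidth}{for every $r>0$ there is $r'>0$ such that every interval of length at least $r$ with endpoints in $\Lambda$ contains a gap of length at least $r'$.}
\end{equation}

If a gap $J$ meets $D_s$, let $sJ$ denote the gap that contains $s(J\cap D_s)$. Joining $J$ to $sJ$ makes the set of gaps a locally finite graph. Let $\Phi$ be a finite set of gaps that includes the unbounded gaps and every gap containing an endpoint of some $D_s$. If $J\notin\Phi$ and $\overline J$ meets $D_s$, then $\overline J\subset D_s$ and $sJ$ is the ordinary image of $J$.

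\begin{definition}
The \emph{level} $n(J)\in\NN\cup\{\infty\}$ of a gap $J$ is its distance to $\Phi$ in this graph.
\end{definition}

Each finite level contains finitely many gaps. By (c), every open interval that meets $\Lambda$ contains a gap of finite level. Fix $\ve_\Phi\in(0,\delta)$ smaller than the length of every gap of level at most $1$.

A word $g=s_m\circ\dots\circ s_1$ is \emph{$\ve$-low} on an interval $I$ if it is defined on $I$ and all the partial images $I,s_1I,\dots,gI$ have length at most $\ve$.

\begin{lemma}\label{lem: raise}
Let $\ve\leqslant\ve_\Phi$. Let $I$ be an interval with endpoints in $\Lambda$ and $|I|\leqslant\ve$, which contains a gap $J$ of finite level. Then there is a word $g$ that is $\ve$-low on $I$, satisfies $|gI|>\ve/M$, and lowers the level of $J$ with each letter.
\end{lemma}

\begin{proof}
Follow a shortest path from $J$ to $\Phi$, and stop as soon as the image of $I$ is longer than $\ve/M$. Until then each letter is defined on the current image, because $\ve<\delta$. We stop before reaching $\Phi$, by the choice of $\ve_\Phi$.
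\end{proof}

\subsection{Distortion estimates}

The first lemma combines the classical estimate of Denjoy and Schwartz \cite{Sch63} with the erasure of loops.

\begin{lemma}\label{lem: loops}
For every $K\geqslant1$ there is $\ve(K)\in(0,\ve_\Phi]$ with the following property. Let $g$ be $\ve(K)$-low on a gap $J$. Then there is a word $g_0$, defined on $J^{3K}$ and of distortion at most $\log2$ there, such that $g$ is defined and agrees with $g_0$ at every point of $J^K$ which is an endpoint of a gap of length at least $|J|/K$. If the partial images of $J$ are pairwise distinct, one can take $g_0=g$.
\end{lemma}

\begin{proof}
Let $\tau(\ve)$ be the total length of the gaps of length at most $\ve$. It tends to $0$ with $\ve$. Call a word \emph{simple} at a gap $J$ if it is $\ve$-low on $J$ and the partial images of $J$, except possibly the last, are pairwise distinct.

Given $\eta\in(0,\log2)$, we claim that for small $\ve$ every word that is simple at $J$ is defined on $J^{8K}$ and has distortion at most $\eta$ there. Argue by induction on the length. While the distortion is at most $\log2$, each partial image of $J^{8K}$ is at most $34K$ times as long as the corresponding image of $J$. So the next letter is defined on it if $34K\ve\leqslant\delta$, and the total distortion is at most $34KM\tau(\ve)$. This proves the claim. We choose $\eta$ with $2K(e^\eta-1)<1/(4K)$, and then $\ve=\ve(K)$.

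Call the points described in the statement \emph{marked}. They include the endpoints of $J$. By induction on the length of $g$ we construct an $\ve$-low word $g_0$ whose partial images of $J$ are pairwise distinct and which agrees with $g$ at the marked points.

Suppose that $g_0$ has been constructed for $g$ and that $sg$ is $\ve$-low on $J$. The images under $g$ of the marked points lie within $\delta$ of $gJ$, so $s$ is defined at them. If $sgJ$ is not a partial image of $J$ under $g_0$, take $sg_0$. Otherwise write $sg_0=fg_1$, where $g_1$ is an initial subword of $g_0$ and $f$ is simple at $J_1=g_1J$, with $fJ_1=J_1$. It suffices to show that $f$ fixes $y_1=g_1(y)$ for every marked $y$, since we can then take $g_1$.

The map $f$ fixes both endpoints of $J_1$, so $e^{-\eta}\leqslant f'\leqslant e^\eta$ on $J_1^{8K}$. As $y_1\in J_1^{2K}$, we get
\[|f(y_1)-y_1|<\frac{|J_1|}{4K}.\]
The point $y_1$ bounds an interval of length $|J_1|/(2K)$ that is free of $\Lambda$. Hence $f(y_1)$ bounds, on the same side, such an interval of length $|J_1|/(4K)$. Both points belong to $\Lambda$, so they are equal.
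\end{proof}

Let $\omega$ be a nondecreasing common modulus of continuity of the functions $s''/s'$, with $\omega(r)\geqslant r$. By the Dini condition we may assume that $\sum_{m\geqslant 0}\omega(2^{-m})<\infty$. If $J$ is an interval compactly contained in the interior of $I$, and $I_-,I_+$ are the components of $I\setminus J$, put
\[\chi(J,I)=\frac{|J|\,|I|}{|I_-|\,|I_+|}.\]
This cross-ratio is invariant under M\"obius maps, and it decreases when $I$ is enlarged. In the next estimate it matters that only the \emph{shorter} component appears in front of $\omega$.

\begin{lemma}\label{lem: cross-ratio}
There is $C>0$ such that for all $s\in\cS$ and $J\subset I\subset D_s$ as above,
\[\left|\log\frac{\chi(sJ,sI)}{\chi(J,I)}\right|\leqslant C\bigl(|J|+\min\{|I_-|,|I_+|\}\bigr)\,\omega(|I|).\]
\end{lemma}

\begin{proof}
We can write $s=\gamma\circ u$ on $I$, where $\gamma$ is a M\"obius map and $|u''/u'|\leqslant\kappa:=C'\omega(|I|)$. For short $I$, take $\gamma$ with the same $2$-jet as $s$ at a point of $I$. For the remaining $I$, take $\gamma=\mathrm{id}$.

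Assume that $|I_-|\leqslant|I_+|$, and let $P=I_-\cup J$. Then
\[\chi(J,I)=\frac{|J|}{|I_-|}\left(1+\frac{|P|}{|I_+|}\right).\]
Under $u$, the logarithm of the first factor changes by at most $\kappa|P|$. The logarithm of $|P|/|I_+|$ changes by at most $\kappa|I|$, which is bounded. Hence the logarithm of the second factor changes by $O(\kappa|I|\cdot|P|/|I|)=O(\kappa|P|)$.
\end{proof}

\section{Levels of gaps}\label{sec: levels}

\subsection{Every gap is close to a lower one}

\begin{proposition}\label{prop: key}
There is $C_0>0$ such that every gap $J$ with $0<n(J)<\infty$ lies within distance $C_0|J|$ of a gap of lower level.
\end{proposition}

\begin{proof}
Remove from $\RR$ the finitely many gaps of level less than $n(J)$, and let $I(J)$ be the component of the remainder that contains $J$. It is a compact interval. Since $\Lambda$ is perfect, its interior contains $\overline J$. Let $P(J)$ be the shorter component of $I(J)\setminus J$. We must show that $|P(J)|\leqslant C_0|J|$.

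Suppose that $n(J)\geqslant2$, and choose $s$ with $n(sJ)=n(J)-1$. The interval $I(J)$ contains no endpoint of $D_s$, so it lies in $D_s$. All gaps in $I(J)$ have level at least $n(J)$, so all gaps in $sI(J)$ have level at least $n(J)-1$. Therefore $sI(J)\subset I(sJ)$. By monotonicity of $\chi$ and Lemma~\ref{lem: cross-ratio},
\begin{equation}\label{eq: one step}
\log\chi(J,I(J))\geqslant\log\chi(sJ,I(sJ))-C\bigl(|J|+|P(J)|\bigr)\,\omega(|I(J)|).
\end{equation}

Take a path $J=J_n,J_{n-1},\dots,J_1$ with $n(J_k)=k$, and write $I_k=I(J_k)$ and $P_k=P(J_k)$. Let $j<k$. The interval $I_k$ avoids $J_j$ and all gaps of level less than $j$. So if $P_k$ meets $P_j$, then $I_k\subset P_j$, and hence $|I_k|<|I_j|/2$. It follows that for each $r>0$ the intervals $P_k$ with $r/2<|I_k|\leqslant r$ are pairwise disjoint. The gaps $J_k$ are pairwise disjoint as well. With $d=\operatorname{diam}\Lambda$, we obtain
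\[\sum_{k}\bigl(|J_k|+|P_k|\bigr)\,\omega(|I_k|)\leqslant d\,\omega(d)+d\sum_{m\geqslant0}\omega(2^{-m}d)<\infty.\]
This bound does not depend on $J$, and there are finitely many gaps of level $1$. Summing \eqref{eq: one step} along the path gives $\chi(J,I(J))\geqslant c$ for a constant $c>0$. Finally, $\chi(J,I(J))\leqslant a(2+a)$ with $a=|J|/|P(J)|$, so $a$ is bounded below.
\end{proof}

\subsection{Bridges}

A \emph{bridge} is the compact interval $B$ between two distinct gaps. We call these gaps its left gap $B^-$ and its right gap $B^+$. The set $B\cap\Lambda$ is open and closed in $\Lambda$. For $R\geqslant1$, we call $B$ an \emph{$R$-bridge} if $B^-$ and $B^+$ have finite level and length at least $|B|/R$.

\begin{lemma}\label{lem: bridges}
There are $R_0\geqslant1$ and $c_0\in(0,1)$ such that:
\begin{enumerate}[\indent(1)]
\item every gap $J$ with $0<n(J)<\infty$ is joined by an $R_0$-bridge to a gap of lower level;
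\item every bridge $B$ between gaps of finite level satisfies $|B|\geqslant c_0\min\{|B^-|,|B^+|,1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K=C_0+1$ and $\ve=\ve(K)$. Let $J$ be a gap of finite level with $|J|\leqslant\ve$. By Lemmas~\ref{lem: raise} and~\ref{lem: loops}, there is a word $g$ of some length $m$, with distortion at most $\log2$ on $J^{3K}$, such that $\ve/M<|gJ|\leqslant\ve$ and $n(gJ)=n(J)-m$. The image of $J^{3K}$ contains $(gJ)^K$.

(1) We may ignore the finitely many gaps longer than $\ve$. By Proposition~\ref{prop: key}, there is a gap $J'$ with $n(J')<n(gJ)$ within distance $C_0|gJ|$ of $gJ$. As $gJ$ ranges over a finite set, $|J'|$ is bounded below. Pulling $J'\cap(gJ)^K$ back by $g$, we find a gap within distance $2C_0|J|$ of $J$, whose length is at least a fixed multiple of $|J|$. Its level is at most $n(J')+m<n(J)$.

(2) There are finitely many bridges between gaps of length at least $\ve/(2M)$, so their lengths are bounded below. Let $J$ be the shorter of $B^\pm$. We may assume that $|B|\leqslant|J|\leqslant\ve$. Then $gB$ is one of those finitely many bridges, and $|B|/|J|\geqslant|gB|/(2\ve)$.
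\end{proof}

\begin{lemma}\label{lem: stable}
For every $R\geqslant R_0$ there is $\ve_R\in(0,\ve_\Phi]$ such that, if $g$ is $\ve_R$-low on an $R$-bridge $B$, then $gB$ is a $2R$-bridge.
\end{lemma}

\begin{proof}
Choose $\ve_R<c_0$ with $2M\ve_R/c_0\leqslant\ve(R)$. Let $J$ be the shorter of $B^\pm$, so that $|B|/R\leqslant|J|\leqslant|B|/c_0$. Both endpoints of $B$ lie in $J^R$ and bound gaps of length at least $|J|$.

Suppose that an initial subword $u$ of $g$ is $\ve(R)$-low on $J$. By Lemma~\ref{lem: loops}, we have $uB=u_0B$ and $uJ=u_0J$ for a word $u_0$ of distortion at most $\log2$ on $J^{3R}$. Hence $uB$ is a $2R$-bridge and $|uJ|\leqslant2|uB|/c_0\leqslant\ve(R)/M$. So the next initial subword is again $\ve(R)$-low on $J$. The lemma follows by induction.
\end{proof}

\begin{definition}
For $R\geqslant R_0$, let $\cA=\cA_R$ be the set of all bridges $gB$, where $B$ is an $R$-bridge and $g$ is $\ve_R$-low on $B$.
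\end{definition}

This family has the following properties.
\begin{enumerate}[\indent({A}1)]
\item Its members are $2R$-bridges. In particular, only finitely many of them are longer than any given $r>0$.
\item It contains every $R$-bridge of length at most $\ve_R$.
\item If $g$ is $\ve_R$-low on a bridge $B$, then $B\in\cA$ if and only if $gB\in\cA$.
\item For all but finitely many $B\in\cA$, there is a word that has distortion at most $\log2$ on $B^1$ and maps $B$ onto a bridge from a fixed finite set.
\end{enumerate}
To see (A4), apply Lemmas~\ref{lem: raise} and~\ref{lem: loops} with $K=2R$ to the shorter of $B^\pm$. Both gaps of the image of $B$ then have length at least $\ve(2R)/(2M)$.

\section{Radial and parabolic points}\label{sec: parabolic}

Fix $R\geqslant R_0$. A point of $\Lambda$ is \emph{$R$-radial} if it lies in arbitrarily small members of $\cA_R$. By (A3) this property is constant along orbits. By (A4) it implies that the point is radial. In this section we describe the other points. We work on their right side; the left side is symmetric.

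\subsection{Windows}

\begin{definition}
Let $x<b$ be points of $\Lambda$ such that $\Lambda$ accumulates at $x$ from the right and $b$ is the left endpoint of a bounded gap $J$. The interval $V=[x,b]$ is a \emph{window} with \emph{tip} $x$ if the members of $\cA$ whose right endpoint lies in $V$ cover $\Lambda\cap(x,b]$ and do not contain $x$. We write $V^\sharp=V\cup\overline J$.
\end{definition}

A window is determined by $b$. Indeed, its tip is the largest point of $\Lambda\cap(-\infty,b]$ that lies in no member of $\cA$ contained in $(-\infty,b]$.

The members of $\cA$ with right endpoint in $V$ lie in $(x,b]$. By (A1), each is contained in a maximal one. The maximal ones cannot accumulate at a point $y\in(x,b]$. Otherwise their lengths would tend to $0$, and a member covering $y$ would contain infinitely many of them. So they form a sequence $B_0,B_1,\dots$, in which the left endpoints and the right endpoints both decrease strictly to $x$. We call it the \emph{chain} of $V$.

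Let $b_i$ be the right endpoint of $B_i$, and let $J_i=B_i^+$. Two consecutive bridges $B_{i+1}$ and $B_i$ either overlap or are separated exactly by $J_{i+1}$. Each interval $V_i=[x,b_i]$ is again a window, with chain $B_i,B_{i+1},\dots$.

Put $\ve'_R=\ve_R/(2RM)$.

\begin{lemma}\label{lem: transport}
If $V$ is a window with chain $(B_i)$ and $g$ is $\ve'_R$-low on $V^\sharp$, then $gV$ is a window with chain $(gB_i)$.
\end{lemma}

\begin{proof}
It suffices to treat one letter $s$. A member of $\cA$ with right endpoint in $V$ has its right gap inside $V^\sharp$, so its length is at most $2R\ve'_R=\ve_R/M$. It therefore lies in $D_s$, and its image belongs to $\cA$ by (A3). The same applies to $s^{-1}$ and $sV$. So $s$ induces a bijection between the members with right endpoint in $V$ and those with right endpoint in $sV$.
\end{proof}

\begin{lemma}\label{lem: window exists}
If $x\in\Lambda$ is not $R$-radial and $\Lambda$ accumulates at $x$ from the right, then $x$ is the tip of a window.
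\end{lemma}

\begin{proof}
Choose $r>0$ such that $2Rr\leqslant\ve_R$ and no member of $\cA$ of length at most $2Rr$ contains $x$. By (A1),
\begin{equation}\label{eq: misses x}
\text{a member of $\cA$ adjacent to a gap contained in $(x,x+r)$ does not contain $x$.}
\end{equation}

We claim that every $y\in\Lambda\cap(x,x+r)$ lies in a member of $\cA$ contained in $(x,\infty)$. Take a gap of finite level in $(x,y)$. By Lemma~\ref{lem: bridges}(1), it is connected to $\Phi$ by a finite sequence of gaps, in which consecutive gaps are joined by $R_0$-bridges. No gap of $\Phi$ is contained in $(x,y)$, so there is a first gap of the sequence that is not contained in $(x,y)$. The bridge joining it to its predecessor belongs to $\cA$ by (A2), and it contains $x$ or $y$. By \eqref{eq: misses x} it does not contain $x$. This proves the claim.

Now take $y\in\Lambda$ close to $x$ on the right. Let $B$ be maximal among the members of $\cA$ that contain $y$ and lie in $(x,\infty)$. Its left gap is contained in $(x,y)$, so $|B|\leqslant2R(y-x)$. If $y$ is close enough to $x$, then $B\cup B^+\subset(x,x+r)$. Let $b$ be the right endpoint of $B$.

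By \eqref{eq: misses x}, no member with right endpoint in $[x,b]$ contains $x$. A point of $\Lambda\cap(x,b]$ outside $B$ lies in a member contained in $(x,\infty)$. That member cannot extend beyond $b$, since it would then strictly contain $B$. Hence $[x,b]$ is a window.
\end{proof}

\subsection{Periodicity}

\begin{proposition}\label{prop: periodic}
The tips of windows lie in finitely many orbits. If $V$ is a window with tip $x$ and chain $(B_k)$, then there are $i\geqslant0$, $q\geqslant1$ and a word $f$ defined on $V_i^\sharp$ such that
\[f(x)=x\qquad\text{and}\qquad fB_k=B_{k+q}\quad\text{for all }k\geqslant i.\]
In particular, the iterates of $f$ contract $V_i$ to $x$.
\end{proposition}

\begin{proof}
For every large $k$ we have $|V_k^\sharp|\leqslant\ve'_R$. By Lemma~\ref{lem: raise}, there is a word $g$ that is $\ve'_R$-low on $V_k^\sharp$ and satisfies $|gV_k^\sharp|>\ve'_R/M$. By \eqref{eq: gap inside}, the interval $gV_k^\sharp$ contains a gap of length at least $r'$, where $r'>0$ does not depend on $V$ or $k$. By Lemma~\ref{lem: transport}, $gV_k$ is a window with chain $(gB_i)_{i\geqslant k}$. So for some $i\geqslant k$ this gap equals $gJ_i$ or lies in $gB_i$. In both cases $|gJ_i|\geqslant r'/(2R)$.

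A window is determined by its right endpoint. Hence $gV_i$ belongs to a finite set of windows that does not depend on $V$ or $k$. This proves the first assertion.

Since $k$ can be arbitrarily large, there are $i<j$ and words $g_i,g_j$, which are $\ve'_R$-low on $V_i^\sharp$ and $V_j^\sharp$ respectively, such that $g_iV_i=g_jV_j$. The word $f=g_j^{-1}g_i$ is $\ve'_R$-low on $V_i^\sharp$ and maps $V_i$ onto $V_j$. By Lemma~\ref{lem: transport}, it maps the chain of $V_i$ to the chain of $V_j$. So we can take $q=j-i$.
\end{proof}

Since $\Lambda$ is perfect, Lemma~\ref{lem: window exists} and Proposition~\ref{prop: periodic} show that the points which are not $R$-radial form finitely many orbits. We use this twice, to make final choices of $\Phi$ and of $R$.

\paragraph{The choice of $\Phi$.}
An endpoint of a gap of infinite level is not $R$-radial, because a member of $\cA$ that contains it must contain the whole gap. Hence the graph of gaps has finitely many components. We add one gap from each component to $\Phi$. Everything above applies to this larger set, with new constants. From now on, \emph{every gap has finite level}.

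\paragraph{The choice of $R$.}
Suppose that $x\in\Lambda$ is fixed by a word $f$ with $f'(x)<1$, and let $B$ be a small bridge containing $x$. The iterates of $f$ have bounded distortion on a neighborhood of $B$. So the bridges $f^kB$ are all $R$-bridges for some $R$, and $x$ is $R$-radial for every large $R$. By (A1) and (A2), every $R_0$-radial point is $R$-radial when $R\geqslant2R_0$. Only finitely many orbits are not $R_0$-radial. We can therefore fix $R\geqslant 2R_0$ such that all hyperbolic fixed points in $\Lambda$ are $R$-radial.

With these choices, we call a point of $\Lambda$ \emph{parabolic} if it is not $R$-radial. We have proved the following.

\begin{corollary}\label{cor: geometric finiteness}
The parabolic points form finitely many orbits, and all other points of $\Lambda$ are radial. On each side from which $\Lambda$ accumulates, a parabolic point $x$ is a topologically attracting fixed point of a word $f$ with $f'(x)=1$.
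\end{corollary}

\section{The Markov structure}\label{sec: Markov}

\subsection{An almost invariant family of intervals}

The bridges in $\cA$ give small neighborhoods of the $R$-radial points. We now add windows, to serve as one-sided neighborhoods of the parabolic points.

Take one point $x$ from each parabolic orbit, and each side from which $\Lambda$ accumulates at it. We again describe the right side. Fix a window $V$ with tip $x$ and a word $f$ as in Proposition~\ref{prop: periodic}. After shrinking $V$, we may assume that $fJ_k=J_{k+q}$ for all $k\geqslant0$.

The iterates of $f$ have bounded distortion on $[b_q,b_0]\cup J_0$, because the images of this interval have finite total length. So the ratios $|J_{k+1}|/|J_k|$ are bounded above and below. Since $f'(x)=1$, we also have $|J_{k+q}|/|J_k|\to1$. Hence there is $C_1\geqslant1$ such that, for each $m$ and all $k$ large enough in terms of $m$,
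\begin{equation}\label{eq: comparable}
C_1^{-1}\leqslant |J_l|/|J_k|\leqslant C_1\qquad\text{for }k\leqslant l\leqslant k+m.
\end{equation}
Fix $m>8RC_0C_1^2$, and then $i_0$ such that \eqref{eq: comparable} holds for $k\geqslant i_0$. Put $K=(m+1)(2R+1)C_1$ and $\ve_*=\min\{\ve(K),\ve'_R\}$. Consider the windows
\[gV_i,\qquad\text{where $i\geqslant i_0$ and $g$ is $\ve_*$-low on $V_i^\sharp$.}\]
Let $\cV$ be the set of all such windows, for the finitely many choices of $x$ and of a side.

\begin{lemma}\label{lem: null}
For every $r>0$, only finitely many $W\in\cV$ satisfy $|W^\sharp|\geqslant r$.
\end{lemma}

\begin{proof}
Let $W=gV_i$, and write $J'_k=gJ_k$ and $B'_k=gB_k$ for $k\geqslant i$. By \eqref{eq: comparable} and (A1), the gaps $J_k,\dots,J_{k+m}$ lie in $J_k^K$. Lemma~\ref{lem: loops}, applied to $J_k$, gives
\begin{equation}\label{eq: comparable 2}
(2C_1)^{-1}\leqslant|J'_l|/|J'_k|\leqslant2C_1\qquad\text{for }i\leqslant k\leqslant l\leqslant k+m.
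\end{equation}

Let $J$ be a gap of least level in $W^\sharp$. Its level is positive, because $|W^\sharp|\leqslant\ve_\Phi$. By Proposition~\ref{prop: key}, $J$ lies within distance $C_0|J|$ of an endpoint of $W^\sharp$. Let $k\geqslant i$ be the largest index such that $J$ equals $J'_k$ or lies to its left. Then $J=J'_k$ or $J\subset B'_k$, so $|J|\leqslant2R|J'_k|$.

The gaps $J'_{k+1},\dots,J'_{k+m}$ lie between $J$ and the tip of $W$. By \eqref{eq: comparable 2}, their total length is at least $m|J'_k|/(2C_1)>C_0|J|$. If $k\geqslant i+m$, then the gaps $J'_{k-m},\dots,J'_{k-1}$ lie between $J$ and the right endpoint of $W^\sharp$. Their total length is at least $m|J'_k|/(4C_1^2)>C_0|J|$, so $J$ would be too far from both endpoints. Therefore $k<i+m$, and
\[|J'_i|\geqslant\frac{|J'_k|}{2C_1}\geqslant\frac{|J|}{4RC_1}.\]

Suppose now that $|W^\sharp|\geqslant r$. By \eqref{eq: gap inside}, $W^\sharp$ contains a gap from a finite set that depends only on $r$. This bounds the level of $J$ from above, and hence bounds $|J|$ from below. So $J'_i$ ranges over a finite set, and it determines $W$.
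\end{proof}

\begin{proposition}\label{prop: family}
The family $\cW=\cA\cup\cV$ has the following properties.
\begin{enumerate}[\indent({W}1)]
\item For each $r>0$, only finitely many members are longer than $r$.
\item There is $\ve_0\in(0,\ve_\Phi]$ such that, if $W\in\cW$ has length at most $\ve_0$ and meets $D_s$, then $W\subset D_s$ and $sW\in\cW$.
\item For every $x\in\Lambda$ and each side from which $\Lambda$ accumulates at $x$, there are arbitrarily small members that contain a one-sided neighborhood of $x$ on that side.
\item An endpoint of a gap, or a parabolic point, is interior to only finitely many members. Every endpoint of a member is a point of one of these two kinds.
\end{enumerate}
\end{proposition}

\begin{proof}
Property (W1) follows from (A1) and Lemma~\ref{lem: null}.

For (W2), note that a member which meets $D_s$ also meets $D_s\cap\Lambda$. For bridges we use (A3). By Lemma~\ref{lem: null}, all but finitely many $W\in\cV$ satisfy $|W^\sharp|\leqslant\ve_*/M$, and for these $s$ is $\ve_*$-low on $W^\sharp$.

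Property (W3) holds at $R$-radial points by definition. At a parabolic point $g(x)$, where $x$ is the chosen representative of the orbit, use the windows $gV_i$ with $i$ large.

For (W4), a member that has an endpoint of a gap in its interior contains that gap. A member that has a parabolic point $y$ in its interior contains a bridge of $\cA$ through $y$. In both cases its length is bounded below, and (W1) applies. The last statement is clear from the construction.
\end{proof}

\subsection{The counting function}

Define $N:\RR\to\NN\cup\{\infty\}$ by
\[N(y)=\#\{W\in\cW:\ y\text{ lies in the interior of }W\}.\]
The function $N$ is finite and constant on the closure of each gap, and we write $N(J)$ for its value on $J$. On $\Lambda$ it is finite exactly at the endpoints of gaps and at the parabolic points.

For $k\in\NN$, the set $U_k=\{N>k\}$ is open. We call the components of the sets $U_k$ \emph{cylinders}. The \emph{depth} of a cylinder $I$ is $\dep(I)=\min_IN$. Its \emph{children} are the components of $U_{\dep(I)}$ contained in $I$. A \emph{similarity} between cylinders $I$ and $I'$ is a word $g$ that maps $\overline I$ onto $\overline{I'}$ and satisfies $N\circ g=N+c$ on $I$ for a constant $c$. Necessarily $c=\dep(I')-\dep(I)$, and $g$ restricts to similarities between the children of $I$ and those of $I'$.

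\begin{theorem}\label{thm: Markov}
The following hold for every Cantor system.
\begin{enumerate}[\indent(1)]
\item\label{M1} The complement of each $U_k$ is a finite union of closures of gaps and of points of $\Lambda$. The largest length of a component of $U_k$ tends to $0$ as $k\to\infty$. Each cylinder has finitely many children, and at least two.
\item\label{M2} For every word $g$ there is a step function $c_g:D_g\to\ZZ$ with $N\circ g=N+c_g$. Its jumps lie in $\Lambda\cap\{N<\infty\}$.
\item\label{M3} For every word $g$ and all large $k$, if a component $I$ of $U_k$ meets $D_g$, then $c_g$ equals a constant $c$ on $I$, and $g$ is a similarity from $I$ to a component of $U_{k+c}$.
\item\label{M4} There are finitely many similarity classes of cylinders.
\item\label{M5} Any two similarities from $I$ to $I'$ agree on $\Lambda\cap\overline I$.
\end{enumerate}
\end{theorem}

\begin{proof}
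\eqref{M1} By (W3), on each side from which $\Lambda$ accumulates at $x\in\Lambda$, the set $U_k$ contains a punctured one-sided neighborhood of $x$. The first statement follows by compactness of $\Lambda$. Each gap is disjoint from $U_k$ for large $k$, so the second statement follows from \eqref{eq: gap inside}. Finally, $I\setminus U_{\dep(I)}$ is a nonempty finite union of compact intervals and points inside the open interval $I$.

\eqref{M2} By composition it suffices to treat $s\in\cS$. By (W1) and (W2), $s$ induces a bijection between the members of $\cW$ that meet $D_s$ and those that meet $s(D_s)$, after finitely many members are removed on each side. Hence $N\circ s$ and $N$ differ by a finite signed sum of indicator functions of intervals. The jumps of this sum occur at points $y\in\Lambda$ such that $y$ or $s(y)$ is an endpoint of a member. There $N(y)$ is finite by (W4).

\eqref{M3} Take $k$ large enough that $U_k$ contains no jump of $c_g$ and no endpoint of $D_g$. We also require that $k+\min c_g$ be nonnegative and at least $N(g(y))$ for every jump $y$. Then $\overline I\subset D_g$, the function $c_g$ equals a constant $c$ on $I$, and $gI\subset U_{k+c}$. Let $y$ be an endpoint of $I$. If $y$ is a jump, then $N(g(y))\leqslant k+c$ by the choice of $k$. Otherwise $N(g(y))=N(y)+c\leqslant k+c$. So $gI$ is a component of $U_{k+c}$.

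\eqref{M4} Fix $x\in\Lambda$ and a side from which $\Lambda$ accumulates at $x$. We claim that some word $g$ has $c_g<0$ on a punctured one-sided neighborhood of $x$.

Let $A$ be the largest value of $N(a)+N(b)$ over the members $[a,b]$ of $\cW$ longer than $\ve_0/M$. It is finite by (W1) and (W4). By (W3), we can choose $A+1$ distinct members that contain one-sided neighborhoods of $x$. Choose one more such member $W$, shorter than all of them and shorter than $\ve_0$. Lemma~\ref{lem: raise} gives a word $g$ that is $\ve_0$-low on $W$ and satisfies $|gW|>\ve_0/M$. By (W2), $gW\in\cW$, and $g$ induces a bijection between the members contained in $W$ and those contained in $gW$.

Let $y\notin\Lambda$ be close to $x$ on the chosen side. At least $A+1$ members that are not contained in $W$ have $y$ in their interior. A member that has $g(y)$ in its interior and is not contained in $gW$ has an endpoint of $gW$ in its interior. There are at most $A$ such members. Hence $N(g(y))<N(y)$, which proves the claim.

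By compactness, finitely many of these punctured neighborhoods cover all but finitely many points of $\Lambda$. Let $k_0$ be large enough that \eqref{M3} holds for the corresponding words and all $k\geqslant k_0$. Every component of $U_k$ meets one of the neighborhoods. So for $k\geqslant k_0$ it is similar to a component of $U_{k'}$ with $k'<k$. By induction, every cylinder is similar to one of the finitely many components of $U_0,\dots,U_{k_0-1}$.

\eqref{M5} A similarity from $I$ to itself preserves $N$ and is increasing. It therefore preserves each of the finitely many components of $U_k\cap I$, for every $k$. By \eqref{M1} it is the identity on $\Lambda\cap\overline I$.
\end{proof}

\section{Proofs of the main results and further discussions}\label{sec: proofs}

For $\lambda\in(0,1]$, define a nonnegative matrix $Q(\lambda)$, acting on functions on the finite set of similarity classes, by
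\[\bigl(Q(\lambda)v\bigr)(I)=\sum_{I'\text{ child of }I}\lambda^{\dep(I')-\dep(I)}\,v(I').\]
All the exponents here are positive integers.

\begin{proof}[Proof of part \eqref{main: 1} of the Main Theorem]
Use the Cantor system attached to $G$ in Section~\ref{sec: prelim}. Its two unbounded gaps form a single gap of the circle, on which $N=0$. Let $g\in G$. By Theorem~\ref{thm: Markov}\eqref{M2}, there is a finite set $E_g\subset\Lambda$ that cuts the circle into arcs, on each of which $N(gJ)-N(J)$ is the same for all gaps $J$. The function $N$ is finite on $E_g$ and on $gE_g$.

Let $\lambda=2^{-t}$, where the integer $t$ is large enough that all row sums of $Q(\lambda)$ are less than $1$. Let $\nu$ be the measure that gives zero mass to $\Lambda$ and spreads the mass $\lambda^{N(J)}$ uniformly over each gap $J$. For a cylinder $I$, let $a(I)$ be the number of gaps $J\subset I$ with $N(J)=\dep(I)$. This depends only on the class of $I$. Every gap in $I$ is counted in this way exactly once, for $I$ or for one of its descendants. Hence
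\[\lambda^{-\dep(I)}\nu(I)=\sum_{n\geqslant0}\bigl(Q(\lambda)^na\bigr)(I)=\bigl((1-Q(\lambda))^{-1}a\bigr)(I).\]
So $\nu(I)$ is finite and rational. An arc whose endpoints lie in $\Lambda\cap\{N<\infty\}$ is a finite disjoint union of cylinders, gaps and points. Its mass is therefore rational, and so is the total mass.

Let $E$ be the union of the sets $E_g\cup gE_g$ over a finite generating set of $G$, and fix $y_0\in E$. Multiply $\nu$ by a positive integer, so that the total mass $q$ and the masses of all arcs between points of $E$ become integers. The measure $\nu$ is atomless and has full support. So $h(y)=\nu([y_0,y])$ defines a homeomorphism from $\Sone$ to $\RR/q\ZZ$, and $h(\Lambda)$ has zero length.

For $g\in G$, let $\rho(g)$ be the homeomorphism that equals $hgh^{-1}$ on $h(\Lambda)$ and is affine on each gap of $h(\Lambda)$. Then $\rho$ is a homomorphism. On each arc cut out by $h(E_g)$, the map $\rho(g)$ has the same slope on all gaps, and this slope is a power of $\lambda$. Since $h(\Lambda)$ is invariant and has zero length, $\rho(g)$ is affine on the whole arc. If $g$ is a generator, the endpoints of these arcs and their images are integers.

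Finally, conjugate by a homeomorphism $\RR/q\ZZ\to\RR/\ZZ$ that maps each interval $[j,j+1]$ affinely onto a standard dyadic interval. The images of the generators then lie in $T$, and hence so does $\rho(G)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: classification}]
One inclusion is part \eqref{main: 1}, because $h(\Lambda)$ is an exceptional minimal set of $\rho(G)$. The other holds because the standard action of $T$ is topologically conjugate to a $C^\infty$ action \cite{GS87}. The countable group $T$ has countably many finitely generated subgroups.
\end{proof}

\begin{proof}[Proof of parts \eqref{main: 2}--\eqref{main: 4} of the Main Theorem, and of Theorem~\ref{thm: foliation}]
It suffices to prove the corresponding statements for a Cantor system. Part \eqref{main: 3} is Corollary~\ref{cor: geometric finiteness}.

We turn to part \eqref{main: 2}. The spectral radius of $Q(\lambda)$ is continuous and tends to $0$ as $\lambda\to0$. At $\lambda=1$ it is at least $2$, because each cylinder has at least two children. Choose $\lambda\in(0,1)$ at which it equals $1$. By the Perron--Frobenius theorem, $Q(\lambda)$ has a nonzero fixed vector $v\geqslant0$. The polynomial $\det(1-Q(\lambda))$ has integer coefficients and constant term $1$, so $\theta=1/\lambda$ is an algebraic integer.

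Give each cylinder $I$ the mass $\lambda^{\dep(I)}v(I)$. This is the sum of the masses of its children. The largest mass of a component of $U_k$ tends to $0$. These masses therefore define a nonzero finite atomless measure $\mu$ on $\Lambda$, which we normalize. By Theorem~\ref{thm: Markov}\eqref{M3}, for every word $g$ and every small cylinder $I\subset D_g$ we have $\mu(gI)=\lambda^{c}\mu(I)$, where $c$ is the value of $c_g$ on $I$. Hence
\[\mu(gA)=\int_A\theta^{-c_g}\,d\mu\qquad\text{for every Borel set }A\subset D_g.\]
The support of $\mu$ is closed and invariant, so it equals $\Lambda$. The jumps of $c_g$ occur at endpoints of gaps and at parabolic points. At an endpoint of a gap, changing a single value makes $c_g|_\Lambda$ locally constant. The remaining jumps lie in the finitely many parabolic orbits. For a group, the map $y\mapsto\mu([y_0,y])$ is the required semiconjugacy.

For part \eqref{main: 4}, fix $x$ and a side from which $\Lambda$ accumulates. Let $I_k$ be the component of $U_k$ that contains a punctured neighborhood of $x$ on this side. If a word $f$ fixes $x$, let $c(f)\in\ZZ$ be the one-sided limit of $c_f$ at $x$. It depends only on the one-sided germ of $f|_\Lambda$, and it is additive under composition. By Theorem~\ref{thm: Markov}\eqref{M3}, for large $k$ the word $f$ is a similarity from $I_k$ to $I_{k+c(f)}$. If $c(f)=0$, then $f$ is the identity on $\Lambda\cap I_k$, by Theorem~\ref{thm: Markov}\eqref{M5}. So the group of germs embeds in $\ZZ$. We also see that $f$ is topologically attracting on this side when $c(f)>0$.

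If $x$ is an endpoint of a gap, it is an endpoint of $I_k$ for all large $k$. Two distinct cylinders among these are similar, and a similarity between them fixes $x$ and has $c(f)\neq0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: dimension}]
Suppose first that $x$ is a flat fixed point of a word $f$. By the preceding proof, we may assume that $f$ is topologically attracting on a side from which $\Lambda$ accumulates, say the right. Take $b\in\Lambda$ close to $x$ on that side, and let $P=[f(b),b]$. Since $\Lambda$ is perfect and invariant, it meets the interior of $P$. Some word $\psi$ therefore maps $x$ into the interior of $P$.

For large $n$, the maps $\psi f^n$ are contractions of $P$ that preserve $\Lambda$. By bounded distortion, their derivatives are comparable to $|f^nP|$. For $n$ of a fixed parity their images are disjoint. Let $t<1$. By flatness, $|f^nP|^{1-t}\leqslant f^n(b)-x$ for large $n$. Since $f^n(b)-x=\sum_{j\geqslant n}|f^jP|$, the series $\sum_n|f^nP|/(f^n(b)-x)$ diverges. Hence $\sum_n|f^nP|^t=\infty$.

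So finitely many of the maps $\psi f^n$, with disjoint images, satisfy $\sum(\min_P(\psi f^n)')^t>1$. Their attractor lies in $\Lambda$ and has dimension at least $t$ \cite[Chapter 9]{Fal}. Thus $\dimH\Lambda=1$.

Conversely, suppose that there is no flat fixed point. By (A1), no $R$-radial point is a density point of $\Lambda$. The parabolic points are countable, so $\Lambda$ has zero length.

Let $B_*$ be any bridge. By (W3), (W4) and compactness, we can cover $\Lambda\cap B_*$ by finitely many arbitrarily small members of $\cW$ contained in $B_*$. A minimal subcover has multiplicity at most $2$, so we can make its total length arbitrarily small. Now replace each window $W$ of the cover by its chain $(B_i)$, whose total length is at most $(2R+1)|W|$. We obtain a countable family $\mathcal C\subset\cA$, of arbitrarily small total length, that covers all but finitely many points of $\Lambda\cap B_*$.

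Each of these chains is eventually shifted by a word that fixes its tip with some finite multiplicity $k+1\geqslant2$. The usual asymptotics at a parabolic fixed point give $|B_i|=O(i^{-(k+1)/k})$. So $\sum_{B\in\mathcal C}|B|^t$ is finite and continuous in $t$ near $t=1$. We can therefore choose $\mathcal C$ and $t<1$ such that
\[\sum_{B\in\mathcal C}\left(\frac{2|B|}{|B_*|}\right)^t\leqslant\frac12.\]

By (A4), every member of $\cA$ is the image of one of finitely many bridges $B_*$ under a word of distortion at most $\log2$. Add the convex hull of $\Lambda$ to this finite set, and choose a common $t<1$. Then the part of $\Lambda$ in any such image $B$ is covered, up to finitely many points, by bridges $B'$ with $\sum|B'|^t\leqslant|B|^t/2$. Each $B'$ is the image of a small member of $\cA$ under a word of distortion at most $\log 2$ on a neighborhood of $B_*$. So it is a $4R$-bridge, provided the covers were chosen fine enough.

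The proof of (A4), with $K=4R$, applies to all $4R$-bridges. We take the finite set of bridges $B_*$ for this larger class from the start, so that the construction can be iterated. It shows that the complement in $\Lambda$ of a countable set has zero $t$-dimensional Hausdorff measure. Hence $\dimH\Lambda\leqslant t<1$.
\end{proof}

\begin{remark}
The proof of Theorem~\ref{thm: Markov}\eqref{M4} gives a Markov map in the usual sense. On each component of $U_{k_0}$, apply the word that lowers its depth. The image is a union of components of $U_{k_0}$, up to finitely many gaps and points, and the pullbacks of this partition shrink to points. By parts \eqref{M3}--\eqref{M5} of that theorem, the action on $\Lambda$ is determined by finite data: the ordered list of children of each class of cylinders, with the gaps or points that separate them, and the action of each generator on the components of one set $U_k$.
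\end{remark}

Apart from Proposition~\ref{prop: key}, the proof of the Main Theorem uses only $C^2$ regularity. In class $C^2$, the errors in \eqref{eq: one step} still tend to $0$ at small scales, but their sum over all scales may diverge. The remaining case of Dippolito's conjecture would follow from a positive answer to the following question.

\begin{question}
Does Proposition~\ref{prop: key} hold for Cantor systems of class $C^2$?
\end{question}

\end{document}
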